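\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\N}{\mathbb N}
\newcommand{\M}{\mathbb M}
\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\diam}{diam}

\title{On the holes and the topology of the range\\ of super-Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\cR$ be the range of super-Brownian motion in dimension $d=2$ or $3$, and call the bounded components of its complement holes. We prove that the number of holes of volume greater than $v$ is almost surely asymptotic to $c\,\cL(1)v^{-d_f/d}$ as $v\downarrow0$, where $\cL$ is the boundary local time measure and $d_f$ is the dimension of $\partial\cR$. In the limit the positions of these holes are distributed according to $\cL$, and their shapes according to a deterministic law. Nevertheless $\cL$ gives no mass to the boundary of any hole: it is carried by the one-point components of $\partial\cR$. For $d=2$ we determine the topology of $\cR$ completely. The holes are Jordan domains with disjoint closures, and up to a homeomorphism of the plane $\cR$ is almost surely one deterministic set.
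\end{abstract}

\section{Introduction and main results}

\subsection{Introduction}

Let $X$ be a super-Brownian motion in $\R^d$ with unit branching rate. We write $\P_{\delta_z}$ for its law when $X_0=\delta_z$ and $\N_z$ for its canonical measure. Throughout, $d=2$ or $3$. The total occupation measure of $X$ then has a density $L^x$, the local time, and the range of $X$ is the compact set $\cR=\overline{\{x:L^x>0\}}$. Put $\cO=\Int\cR$ and
\[
p=\begin{cases}2\sqrt2&\text{if }d=2,\\ (1+\sqrt{17})/2&\text{if }d=3,\end{cases}
\qquad \beta=p-2\in(\tfrac12,1),\qquad d_f=d-\beta .
\]
In statements about $\cR$, ``almost surely'' means both $\P_{\delta_0}$-a.s.\ and $\N_0$-a.e.

The study of the boundary of $\cR$ was begun by Mytnik and Perkins \cite{MP19}, who were prompted in part by an observation of Benjamini on the fractal appearance of tree-indexed random walks. We take the following results as our starting point.

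\begin{theorem}[\cite{MP19,HMP20,Hong20}]\label{known}
Almost surely $\partial\cR$ has Hausdorff dimension $d_f$. As $\lambda\to\infty$, the measures $\lambda^{1+\beta/(4-d)}L^xe^{-\lambda L^x}dx$ converge in measure to a finite random measure $\cL$, the boundary local time. Almost surely the support of $\cL$ is $\partial\cR$, and $\cL$ has finite $s$-energy for every $s<d_f$.
\end{theorem}

The statements on $\cL$ are Theorem 1.3, Corollary 1.7 and Theorem 1.11 of \cite{Hong20}. Related non-hitting probabilities are studied in \cite{AW97} and, for branching random walk, in \cite{LG26}.

These results measure the size of $\partial\cR$, as do the conjectures on Minkowski content in \cite{Hong20}. They do not say how $\partial\cR$ divides space. Call a bounded connected component of $\R^d\setminus\cR$ a \emph{hole}. How many holes are there? Do they touch one another? Is $\partial\cR$ essentially the union of their boundaries?

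For the planar Brownian path the first question is classical. Following a conjecture of Mandelbrot, Mountford \cite{Mou89} and Le Gall \cite{LG91} counted the holes, the number with area greater than $v$ being asymptotic to $2\pi/(v\log^2v)$, and Werner \cite{Wer94} found their limiting shape. In this paper we answer the first and third questions for $\cR$ in both dimensions. In the plane we answer every topological question about $\cR$, by identifying it up to homeomorphism.

\subsection{Main results}

A \emph{shape function} is a bounded measurable function $F$ of a bounded domain which is invariant under similarities. Measurability refers to the $\sigma$-field generated by the sets $\{H:H\supset K\}$, $K$ compact. The \emph{shape} of a domain is its similarity class. We write $|H|$ for the volume of $H$, and $z_H$ for an arbitrary point of $H$.

\begin{theorem}\label{count}
Let $d=2$ or $3$. There are a constant $c_{\ref{count}}\in(0,\infty)$ and a probability measure $\Theta$ on shapes, depending only on $d$, with the following property. For each shape function $F$, almost surely, for all bounded continuous $\phi$,
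\begin{equation}\label{main}
\lim_{v\downarrow0}\ v^{d_f/d}\sum_{\text{holes }H:\ |H|>v}\phi(z_H)F(H)=c_{\ref{count}}\,\Theta(F)\,\cL(\phi).
\end{equation}
In particular $\#\{\text{holes }H:|H|>v\}\sim c_{\ref{count}}\cL(1)v^{-d_f/d}$ almost surely.
\end{theorem}

The exponent $d_f/d$ is $2-\sqrt2$ if $d=2$ and $(9-\sqrt{17})/6$ if $d=3$. So the boundary local time, which is defined through small values of $L^x$, is the counting measure of the small holes. It does not, however, live on their boundaries.

\begin{theorem}\label{dust}
Let $d=2$ or $3$. Almost surely, for $\cL$-a.e.\ $x$ the singleton $\{x\}$ is a connected component of $\R^d\setminus\cO$. Hence $\cL$ does not charge the boundary of any component of $\R^d\setminus\cR$, and the union of the one-point components of $\partial\cR$ has Hausdorff dimension $d_f$.
\end{theorem}

The next result says that the range has no pinch points.

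\begin{theorem}\label{interior}
Let $d=2$ or $3$. Almost surely $\cO$ is connected and dense in $\cR$. Moreover, for every $x\in\partial\cR$ and $\eps>0$ there is a $\delta>0$ such that $\cO\cap B(x,\delta)$ lies in a single component of $\cO\cap B(x,\eps)$.
\end{theorem}

In the plane this leads to a complete description.

\begin{theorem}\label{plane}
Let $d=2$.

(a) Almost surely each component of $\R^2\setminus\cR$, including the unbounded one, is bounded by a Jordan curve. These curves are pairwise disjoint, each is a component of $\partial\cR$, and every other component of $\partial\cR$ is a single point.

(b) There is a deterministic compact set $\cR_*\subset\R^2$ such that, almost surely, some homeomorphism of $\R^2$ maps $\cR$ onto $\cR_*$.
\end{theorem}

The set $\cR_*$ is characterized by three properties listed in Section \ref{s7}.

\begin{remark}\rm
We do not know $c_{\ref{count}}$ or $\Theta$ explicitly. For $d=3$ we have not been able to decide whether two holes can touch.
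\end{remark}

Here is an outline of the proofs. The number of holes is the integral over $x$ of $1/|H_x|$, where $H_x$ is the hole containing $x$. For holes of small diameter the integrand depends only on the range near $x$. We prove a law of large numbers for such local quantities. It rests on the linearization of $\Delta u=u^2$ about its singular solution, as do \cite{MP19,HMP20,Hong20}. We avoid computing two-point limits and instead show that centered local quantities decorrelate at a polynomial rate, which also gives almost sure convergence. Long thin holes are controlled by showing that a typical boundary point is enclosed by $\cO$ at many scales.

Theorem \ref{interior} has two ingredients: ancestral lines stay in $\cO$, and two subtrees whose ranges touch must overlap. The second rests on a uniqueness theorem for large solutions which goes back to V\'eron \cite{Ver01}. Theorem \ref{plane}(b) is proved by successive subdivisions, in the manner of Whyburn's characterization of the Sierpi\'nski carpet \cite{Why58}.

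\medskip
\noindent{\bf Notation and constants.} $B(x,r)$ is an open ball, $B_r=B(0,r)$, $G_r^x=\{z:|z-x|>r\}$ and $G_r=G_r^0$. The symbol $\M$ stands for either $\N_0$ or $\P_{\delta_0}$, and $\xi$ is a Brownian motion started at $z$ under $E_z$. The constants $c,C\in(0,\infty)$ may change from one occurrence to the next. They never depend on the scales $r,\rho,\ell$ or on the points $x,y,z$.

\medskip
\noindent{\bf Organization of the paper.} Section \ref{s2} collects facts on the Brownian snake. Sections \ref{s3} and \ref{s4} treat first and second moments of local functionals. Theorems \ref{count} and \ref{dust} are proved in Section \ref{s5}, Theorem \ref{interior} in Section \ref{s6}, and Theorem \ref{plane} in Section \ref{s7}.

\section{The Brownian snake and its exit measures}\label{s2}

We realize $X$ through the Brownian snake $(W_s,0\le s\le\sigma)$, with lifetime $\zeta_s$ and tip $\hat W_s=W_s(\zeta_s)$; see Chapters IV--VI of \cite{LG99}. Our $\N_z$ is four times the measure used there. Under $\P_{\delta_0}$ the snake is the concatenation of a Poisson family of excursions with intensity $\N_0$. In both cases $\cR=\{\hat W_s:0\le s\le\sigma\}$. The exit measure from an open set $G$ is denoted by $X_G$. Scaling reads
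\begin{equation}\label{scale}
\N_{rz}\big(F(r^{-1}\cR,\ r^{-2}X_{rG}(1))\big)=r^{-2}\,\N_z\big(F(\cR,X_G(1))\big).
\end{equation}

For compact $K$ the function $u_K(z)=\N_z(\cR\cap K\ne\emptyset)$ satisfies
\begin{equation}\label{pde}
\Delta u_K=u_K^2\ \text{ on }K^c,\qquad u_K(z)\le C\,d(z,K)^{-2}.
\end{equation}
With $\lambda_d=2(4-d)$ we have
\begin{equation}\label{point}
u_{\{0\}}(z)=\N_z(0\in\cO)=V(z):=\lambda_d|z|^{-2}.
\end{equation}
The middle term is included because $\N_z(L^0>0)=V(z)$ and $L$ is continuous \cite[Section 1]{Hong20}. Write $V_x=V(\cdot-x)$. We also use that almost surely the starting point belongs to $\cO$; see \cite{HMP20} and the proof of Corollary 1.7 in \cite{Hong20}.

Let $G$ be a ball, or the complement of one or two disjoint closed balls, and suppose that it contains the starting point. Let $\cE_G$ be the $\sigma$-field generated by the snake paths up to their exit from $G$. The \emph{special Markov property} \cite{LG95} (see also \cite[Section 2]{Hong20}) states that, given $\cE_G$, the excursions $W^i$ of the snake outside $G$ form a Poisson process with intensity $\int X_G(dz)\N_z$. Their ranges are contained in $\cR$ and cover $\cR\setminus\overline G$. If $D\supset\overline G$ is another such domain, then $X_D=\sum_iX_D(W^i)$. We often combine this property with the Mecke formula
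\[
E\sum_{w\in\Pi}g(w,\Pi-\delta_w)=\int E\,g(w,\Pi)\,m(dw)
\]
for a Poisson process $\Pi$ with intensity $m$.

Now let $K$ be compact and disjoint from $\overline G$, and put $u=u_K$ and $Z=X_G$. Given $\cE_G$, the range misses $K$ with probability $e^{-Z(u)}$, so $\N_z(1-e^{-Z(u)})=u(z)$. Let $\tau$ be the exit time of $\xi$ from $G$, and set
\[
Ph(z)=E_z\Big(h(\xi_\tau)e^{-\int_0^\tau u(\xi_s)ds};\ \tau<\infty\Big).
\]
Differentiating the Laplace functional of $Z$ gives, for bounded $h,k\ge0$ on $\partial G$,
\begin{align}
\N_z\big(Z(h)e^{-Z(u)}\big)&=Ph(z),\label{m1}\\
\N_z\big(Z(h)Z(k)e^{-Z(u)}\big)&=E_z\int_0^\tau e^{-\int_0^tu(\xi_s)ds}Ph(\xi_t)Pk(\xi_t)\,dt.\label{m2}
\end{align}
Under $\P_{\delta_z}$ both formulas hold as upper bounds, provided $Ph(z)Pk(z)$ is added to the right side of \eqref{m2}.

The exponent $p$ is the positive root of $p(p+2-d)=2\lambda_d$. So $|z|^{-p}$ and $|z|^{p+2-d}$ both solve $\frac12\Delta h=Vh$. By It\^o's formula,
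\begin{equation}\label{super}
P(|\cdot-x|^{-p})\le|\cdot-x|^{-p}\quad\text{if }x\in K,
\end{equation}
with equality if $K=\{x\}$ and $G=G_\rho^x$.

For $x\ne y$ write $\ell=|x-y|$, $U=u_{\{x,y\}}\ge V_x\vee V_y$, and
\[
\Psi(z)=\ell^{-p}\sum_{w\in\{x,y\}}|z-w|^{-p}(|z-w|\wedge\ell)^2 .
\]

\begin{lemma}\label{green}
We have
\begin{align}
E_z\int_0^\infty e^{-\int_0^tV(\xi_s)ds}|\xi_t|^{-2p}1_{\{|\xi_t|\ge\rho\}}dt&\le C\rho^{-\beta}|z|^{-p}\qquad(|z|\ge\rho),\label{g1}\\
E_z\int_0^\infty e^{-\int_0^tU(\xi_s)ds}|\xi_t-x|^{-p}|\xi_t-y|^{-p}dt&\le C\Psi(z).\label{g2}
\end{align}
\end{lemma}

\begin{proof}
For $k\ge0$ put
\[
\psi(z)=\frac{2}{2p+2-d}\Big(|z|^{-p}\int_0^{|z|}k(s)s^{p+1}ds+|z|^{p+2-d}\int_{|z|}^\infty k(s)s^{d-1-p}ds\Big).
\]
If $k$ is bounded with compact support in $(0,\infty)$, then $(-\frac12\Delta+V)\psi=k(|\cdot|)$. It\^o's formula and monotone convergence therefore give $E_z\int_0^\infty e^{-\int_0^tV(\xi_s)ds}k(|\xi_t|)dt\le\psi(z)$ for every $k\ge0$.

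The choice $k(s)=s^{-2p}1_{\{s\ge\rho\}}$ gives \eqref{g1}. For $k(s)=s^{-p}(s\vee\ell)^{-p}$ we get $\psi(z)\le C\ell^{-p}|z|^{-p}(|z|\wedge\ell)^2$. With this $k$,
\[
|z-x|^{-p}|z-y|^{-p}\le2^p\big(k(|z-x|)+k(|z-y|)\big).
\]
Using $U\ge V_x$ for the first term and $U\ge V_y$ for the second proves \eqref{g2}.
\end{proof}

\section{First moments of local functionals}\label{s3}

Let
\[
A_r^x=\{x\notin\cR,\ \cR\cap\overline B(x,r)\ne\emptyset\}.
\]
A \emph{local functional} of radius $M$ is a variable
\[
f=F\big(\cR\cap\overline B_M,\ X_{G_{s_1}}(1),\dots,X_{G_{s_k}}(1)\big)1_{A_M^0},\qquad 0<s_i\le M,
\]
where $F$ is bounded, Borel, and invariant under orthogonal maps acting on its first argument. We call $f$ \emph{geometric} if $k=0$. Local functionals form a vector space, since the radius may always be increased. Let $f_r^x$ be the value of $f$ on the snake translated by $-x$ and then rescaled by $1/r$ as in \eqref{scale}.

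We will use the following consequence of the definition. Suppose $\overline B(x,Mr)$ is disjoint from $\overline G$. Then $f_r^x$ depends only on those excursions $W^i$ outside $G$ that hit $\overline B(x,Mr)$. It vanishes if there are none, and it equals $f_r^x(W^i)$ if $W^i$ is the only one.

\begin{lemma}\label{one}
If $|z-x|\ge2r$, then $\N_z(A_r^x)\le Cr^\beta|z-x|^{-p}$.
\end{lemma}

\begin{proof}
By scaling take $x=0$ and $r=1$. The function $a=\N_\cdot(A_1^0)=u_{\overline B_1}-V$ satisfies $\Delta a=(u_{\overline B_1}+V)a\ge2Va$. It is bounded on $\partial B_2$ and vanishes at infinity. Compare it with $C|z|^{-p}$ by the maximum principle.
\end{proof}

\begin{proposition}\label{mean}
For every local functional $f$ the limit $m(f)=\lim_{|z|\to\infty}|z|^p\N_z(f)$ exists. If $f$ has radius $1$ and $|f|\le1$, then for $|z-x|\ge2r$,
\begin{equation}\label{rate}
\big|\N_z(f_r^x)-m(f)r^\beta|z-x|^{-p}\big|\le Cr^{2\beta}|z-x|^{-p-\beta}.
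\end{equation}
\end{proposition}

\begin{proof}
By scaling assume that $f$ has radius $1$, $|f|\le1$, $x=0$ and $r=1$. The functions $\Phi(z)=\N_z(f)$ and $a(z)=\N_z(A_1^0)$ are radial. Let $|z|>\rho\ge2$ and $Z=X_{G_\rho}$.

Given $\cE_{G_\rho}$, no excursion hits $0$ with probability $e^{-Z(V)}$. Independently, the number of excursions in $A_1^0$ is Poisson with mean $Z(a)$. According as this number is $0$, $1$ or larger, we find
\[
\big|\N_z(f\mid\cE_{G_\rho})-e^{-Z(V)}Z(\Phi)\big|\le2e^{-Z(V)}Z(a)^2 .
\]
Integrate, using \eqref{m1}--\eqref{g1} and Lemma \ref{one}, to get
\[
\big||z|^p\Phi(z)-\rho^p\Phi(\rho)\big|\le C\rho^{-\beta}.
\]
Hence the limit exists, and letting $|z|\to\infty$ gives \eqref{rate}.
\end{proof}

The map $m$ is linear and positive, and $m(f_r^0)=r^\beta m(f)$. For a fixed radius the convergence is uniform over $|f|\le1$. So $m$ is continuous under bounded monotone limits of geometric functionals of that radius.

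Next we show that a point which is close to $\cR$ but outside it is likely to be enclosed by $\cO$. For $1\le j\le k$ let
\[
S_{j,k}=\{\partial B_{2^i}\not\subset\cO\ \text{ for all }j\le i\le k\}.
\]

\begin{lemma}\label{shell}
There is a $\vartheta\in(0,1)$ such that $\N_z(A_1^0\cap S_{j,k})\le C\vartheta^{k-j}|z|^{-p}$ whenever $|z|\ge2^{k+1}$. The same bound holds under $\P_{\delta_z}$.
\end{lemma}

\begin{proof}
Fix $j$. Let $\Phi_k(z)$ be the left side, which is radial, and put $\Phi_{j-1}=\N_\cdot(A_1^0)$. Take $|z|=2^{k+1}$ and $Z=X_{G_{2^k}}$.

On $A_1^0\cap S_{j,k}$ some excursion outside $G_{2^k}$ hits $\overline B_1$, and that excursion belongs to $A_1^0\cap S_{j,k-1}$. The other excursions miss $0$, and the interiors of their ranges do not cover $\partial B_{2^k}$. Let $\pi(Z)$ be the conditional probability, given $\cE_{G_{2^k}}$, that all the excursions miss $0$ and that the interiors of their ranges do cover $\partial B_{2^k}$. By the Mecke formula,
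\[
\Phi_k(2^{k+1})\le\Phi_{k-1}(2^k)\,\N_z\big(Z(1)(e^{-Z(V)}-\pi(Z))\big).
\]
By scaling, the last factor does not depend on $k$. By \eqref{m1} and \eqref{super} it equals $2^{-p}-\N_z(Z(1)\pi(Z))$. To see that it is less than $2^{-p}$, it suffices to show that $\pi(Z)>0$ with positive $\N_z$-measure when $k=0$.

Since the starting point lies in $\cO$, there is a $\delta>0$ with $\N_0(\overline B_\delta\subset\cO,\ \cR\subset B_{1/2})>0$. Partition $\partial B_1$ into $n$ pieces of positive area and diameter at most $\delta$. If $Z$ charges every piece, then $\pi(Z)>0$. Now apply the special Markov property to $B(z,1/2)$. With positive measure its exit measure $Y$ is nonzero. Split the excursions into $n$ independent Poisson families, each issued from $Y/n$. By the first moment formula for exit measures, the $i$th family charges the $i$th piece with positive probability. So $Z$ charges every piece with positive measure.

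Induction and Lemma \ref{one} now give the bound for $|z|=2^{k+1}$. For larger $|z|$, the Mecke formula at radius $2^{k+1}$ gives $\Phi_k(z)\le\Phi_k(2^{k+1})(2^{k+1}/|z|)^p$. Finally, under $\P_{\delta_z}$ the event forces one of the Poisson clusters to lie in $A_1^0\cap S_{j,k}$.
\end{proof}

\section{Second moments and a law of large numbers}\label{s4}

For $x\ne y$ and $r>0$, define
\[
a_x(z)=\N_z(A_r^x),\qquad b(z)=\N_z(A_r^x\cap A_r^y),\qquad e(z)=\N_z(A_r^x,\ y\in\cR).
\]
The first estimate below is of the same type as the two-point bounds in \cite{MP19,HMP20}.

\begin{lemma}\label{two}
Suppose that $\ell=|x-y|\ge8r$.

(i) If $|z-x|\wedge|z-y|>2r$, then $b(z)\le Cr^{2\beta}\Psi(z)$.

(ii) If $2r\le|z-x|\le\ell/2$, then $e(z)\le Cr^\beta\ell^{-2}|z-x|^{-\beta}$.
\end{lemma}

\begin{proof}
(i) Let $G=G_{2r}^x\cap G_{2r}^y$ and $Z=X_G$, and define $P$ with $u=U$. On $A_r^x\cap A_r^y$ no excursion outside $G$ hits $\{x,y\}$. The two balls of radius $r$ are hit either by different excursions or by the same one. Hence
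\[
b(z)\le\N_z\big(e^{-Z(U)}[Z(a_x)Z(a_y)+Z(b)]\big).
\]
Lemma \ref{one} and \eqref{super} give $Pa_w\le Cr^\beta|\cdot-w|^{-p}$ for $w=x,y$. By \eqref{m2} and \eqref{g2} the first term is at most $Cr^{2\beta}\Psi(z)$. On $\partial G$ we have $b\le a_x\wedge a_y\le Cr^\beta\ell^{-p}$. So by \eqref{m1} and \eqref{super} the second term is at most
\[
Cr^{\beta+p}\ell^{-p}\big(|z-x|^{-p}+|z-y|^{-p}\big)\le Cr^{2\beta}\Psi(z).
\]

(ii) Put $K=\overline B(x,r)$. Then $a_x=u_K-V_x$ and $e=a_x-a'$, where $a'=u_{K\cup\{y\}}-U$. By \eqref{pde} and the subadditivity of $u_K$ in $K$,
\[
\Delta a_x=(u_K+V_x)a_x,\qquad\Delta a'\le(u_K+V_x+2V_y)a'.
\]
On the given annulus it follows that
\[
(-\Delta+2V_x)e\le2V_ya_x\le Cr^\beta\ell^{-2}|z-x|^{-p}.
\]
On the inner sphere $e\le V_y\le C\ell^{-2}$, and on the outer sphere $e\le a_x\le Cr^\beta\ell^{-p}$. Since $(-\Delta+2V_x)|z-x|^{-\beta}=(4p-2d)|z-x|^{-p}$ and $4p>2d$, the maximum principle gives (ii).
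\end{proof}

For a local functional $f$ define the random measure
\[
\mu_r^f(dx)=r^{-\beta}f_r^x\,dx .
\]
If $f$ is not geometric, we consider it only where $x$ is at distance more than $Mr$ from the origin.

\begin{proposition}\label{decor}
Let $m(f)=0$, and let $\phi$ be bounded and measurable with compact support in $\R^d\setminus\{0\}$. Then $\M(\mu_r^f(\phi)^2)\le Cr^{1/8}$ for all small $r$, where $C$ depends on $f$ and $\phi$.
\end{proposition}

\begin{proof}
By scaling assume that $f$ has radius $1$ and $|f|\le1$. We must integrate $r^{-2\beta}|\M(f_r^xf_r^y)|$ over $x,y$ in the support of $\phi$. There $\ell$ is bounded and $\Psi(0)\le C\ell^{-\beta}$.

If $\ell<8r$, use $\M(A_r^x)\le a_x(0)\le Cr^\beta$. These pairs contribute at most $Cr^{d_f}$. If $8r\le\ell\le r^{1/8}$, use
\[
\M(A_r^x\cap A_r^y)\le b(0)+a_x(0)a_y(0)\le Cr^{2\beta}\ell^{-\beta}.
\]
These pairs contribute at most $Cr^{d_f/8}$. Both contributions are acceptable since $d_f>1$.

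Suppose now that $\ell>r^{1/8}$. Put $\rho=r^{1/4}$, $G=G_\rho^x\cap G_\rho^y$ and $Z=X_G$, and define $P$ with $u=U$. Condition on $\cE_G$. The product $f_r^xf_r^y$ vanishes unless every excursion misses $\{x,y\}$, which has probability $e^{-Z(U)}$. Among the excursions missing $\{x,y\}$, consider those that hit only $\overline B(x,r)$, those that hit only $\overline B(y,r)$, and those that hit both. These are three independent Poisson families, with mean sizes at most $Z(a_x)$, $Z(a_y)$ and $Z(b)$.

Let $g_x$ be the value of $f_r^x$ computed from the first family alone, and $g_y$ the value of $f_r^y$ computed from the second. They are independent, and $f_r^xf_r^y=g_xg_y$ when the third family is empty. As in the proof of Proposition \ref{mean},
\[
|Eg_x|\le Z(|\varphi|)+2Z(a_x)^2,\qquad|Eg_y|\le Z(a_y),
\]
where $\varphi(z)=\N_z(f_r^x;\ \cR\cap\overline B(y,r)=\emptyset)$. Therefore
\begin{equation}\label{three}
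|\M(f_r^xf_r^y)|\le\M\Big(e^{-Z(U)}\big[Z(|\varphi|)Z(a_y)+2Z(b)+2Z(a_x)^2Z(a_y)\big]\Big).
\end{equation}
We bound the three terms, starting with the last. Put $\eta=(r/\rho)^\beta+(\rho/\ell)^2\le2r^{1/4}$.

On $\partial G$ we have $a_x\vee a_y\le C(r/\rho)^\beta U$. Also $t^3e^{-t}\le C(1-e^{-t})$ and $\M(1-e^{-Z(U)})\le U(0)\le C$. So the third term is at most $C(r/\rho)^{3\beta}=Cr^{2\beta}r^{\beta/4}$.

By Lemma \ref{two}(i), $b\le Cr^{2\beta}\ell^{-p}\rho^{-\beta}$ on $\partial G$. By \eqref{m1} and \eqref{super}, the second term is at most $Cr^{2\beta}\ell^{-p}\rho^2\le Cr^{2\beta}\ell^{-\beta}\eta$.

For the first term, note that $|\varphi(z)|\le|\N_z(f_r^x)|+e(z)+b(z)$. By \eqref{rate} with $m(f)=0$ and by Lemma \ref{two}, this is at most $Cr^\beta\rho^{-p}\eta$ on $\partial B(x,\rho)$. On $\partial B(y,\rho)$ we have $|\varphi|\le a_x\le Cr^\beta\ell^{-p}$. Hence \eqref{super} gives
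\[
P|\varphi|(z)\le Cr^\beta\big(\eta|z-x|^{-p}+(\rho/\ell)^p|z-y|^{-p}\big),\qquad Pa_y(z)\le Cr^\beta|z-y|^{-p}.
\]
By \eqref{m2}, \eqref{g2}, and \eqref{g1} centered at $y$, the first term under $\N_0$ is at most
\[
Cr^{2\beta}\big(\eta\Psi(0)+(\rho/\ell)^p\rho^{-\beta}\big)\le Cr^{2\beta}\ell^{-\beta}\eta .
\]
The extra term $P|\varphi|(0)Pa_y(0)$ that appears under $\P_{\delta_0}$ obeys the same bound.

Thus $r^{-2\beta}|\M(f_r^xf_r^y)|\le C(\ell^{-\beta}r^{1/4}+r^{\beta/4})$. Integrate, and recall that $\beta>1/2$.
\end{proof}

\begin{proposition}\label{lln}
We have $m(1_{A_1^0})>0$. There is a constant $c_{\ref{lln}}>0$ such that, for each geometric local functional $f\ge0$ and each $\theta\in(0,1)$, almost surely
\[
\mu_{\theta^n}^f\longrightarrow c_{\ref{lln}}\,m(f)\,\cL\qquad\text{weakly as }n\to\infty .
\]
\end{proposition}

\begin{proof}
Let $\phi$ be continuous with compact support in $\R^d\setminus\{0\}$. The functional $\tilde f=f-\theta^{-\beta}f_\theta^0$ satisfies $m(\tilde f)=0$ and $\mu_r^{\tilde f}=\mu_r^f-\mu_{\theta r}^f$. By Proposition \ref{decor}, the increments of $\mu_{\theta^n}^f(\phi)$ have summable $L^2$ norms. So this sequence converges almost surely.

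To identify the limit, consider
\[
f^*=X_{G_1}(1)e^{-X_{G_1}(1)}1_{\{X_{G_{1/2}}=0\}}.
\]
This is a local functional with $0\le f^*\le1_{A_1^0}$, because $X_{G_{1/2}}=0$ implies $0\notin\cR$. The measure $\mu_r^{f^*}$ is the measure $\widetilde{\cL}(1)^r$ of \cite{Hong20}. By Theorem 1.13 there, it converges in measure to $c^*\cL$ for a constant $c^*>0$. As $\cL\ne0$, Proposition \ref{decor} forces $m(f^*)>0$, and hence $m(1_{A_1^0})>0$. Applying the same proposition to $f-m(f)f^*/m(f^*)$ shows that the limit of $\mu^f_{\theta^n}(\phi)$ is $c^*m(f)\cL(\phi)/m(f^*)$.

Almost surely $\cR$ is bounded and contains a neighborhood of $0$. So $\cL$ and all the measures $\mu_r^f$, $r\le1$, are supported in one random compact subset of $\R^d\setminus\{0\}$. A countable family of test functions now gives weak convergence.
\end{proof}

\section{Proofs of Theorems \ref{count} and \ref{dust}}\label{s5}

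\begin{proof}[Proof of Theorem \ref{count}]
We may assume that $0\le F\le1$ and $0\le\phi\le1$. Write $v=r^d$, and for now let $r$ tend to $0$ along a sequence $\theta^n$.

\emph{Holes of bounded relative diameter.} Let $H_0$ be the component of $\R^d\setminus\cR$ containing $0$, and set
\[
g_{F,k}=\frac{F(H_0)}{|H_0|}\,1\{0\notin\cR,\ |H_0|>1,\ \diam H_0\le2^{k+1}\}.
\]
This is a geometric local functional of radius $2^{k+2}$. Since $d-\beta=d_f$,
\[
\mu_r^{g_{F,k}}(\phi)=r^{d_f}\sum_{|H|>r^d,\ \diam H\le2^{k+1}r}F(H)\,\frac1{|H|}\int_H\phi(x)\,dx .
\]
By Proposition \ref{lln} this converges almost surely to $c_{\ref{lln}}m(g_{F,k})\cL(\phi)$. By uniform continuity, the average of $\phi$ over $H$ may be replaced by $\phi(z_H)$.

\emph{The remaining holes.} Every hole with $|H|>r^d$ satisfies
\begin{equation}\label{collar}
|\{x\in H:d(x,\cR)\le r\}|\ge cr^d .
\end{equation}
Indeed, either this set is all of $H$, or by connectedness $H$ has a point at distance exactly $r/2$ from $\cR$. In the latter case the set contains the ball of radius $r/2$ about that point.

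Suppose also that $\diam H>2^{k+1}r$. Then for each $x\in H$ the hole meets every sphere $\partial B(x,2^ir)$, $1\le i\le k$. Let $t_k$ be the indicator of $A_1^0\cap S_{1,k}$, which is a geometric local functional. By \eqref{collar},
\begin{equation}\label{tail}
r^{d_f}\#\{H:|H|>r^d,\ \diam H>2^{k+1}r\}\le C\mu_r^{t_k}(1).
\end{equation}
By Proposition \ref{lln} and Lemma \ref{shell}, the right side converges almost surely to a limit which is at most $C\vartheta^k\cL(1)$.

\emph{The limit.} The numbers $m(g_{F,k})$ increase with $k$. They are bounded, because \eqref{collar} gives $\mu_r^{g_{F,k}}(1)\le C\mu_r^{f}(1)$ with $f=1_{A_1^0}$. Let $\kappa(F)=\lim_km(g_{F,k})$. As a bounded increasing limit of measures, $\kappa$ is a finite measure on shapes. Letting $k\to\infty$ in the two preceding steps, we see that the left side of \eqref{main} tends to $c_{\ref{lln}}\kappa(F)\cL(\phi)$ along $r=\theta^n$. The sum in \eqref{main} is monotone in $v$, so letting $\theta\uparrow1$ through the rationals gives the limit along all $v\downarrow0$.

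It remains to check that $\kappa(1)>0$. Choose $k$ with $m(t_k)<m(1_{A_1^0})$. On $A_1^0\setminus S_{1,k}$ we have $H_0\subset B_{2^k}$, and $|H_0|>0$ since $H_0$ is open. By monotone continuity of $m$, there is a $v_0>0$ such that
\[
m\big(1\{0\notin\cR,\ |H_0|>v_0,\ \diam H_0\le2^{k+1}\}\big)>0 .
\]
Rescaling by $v_0^{-1/d}$ shows that $m(g_{1,k'})>0$ for large $k'$. Take $c_{\ref{count}}=c_{\ref{lln}}\kappa(1)$ and $\Theta=\kappa/\kappa(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dust}]
Fix $\rho>0$, and let $N_\rho$ be the union of the components of $\R^d\setminus\cO$ of diameter greater than $\rho$. Let $0<\delta<\rho/6$ and $r<\delta/2$. Let $T_r$ be the set of $x$ such that $\partial B(x,2^ir)\not\subset\cO$ whenever $\delta\le2^ir\le\rho/3$. By connectedness, $T_r$ contains the open $\delta$-neighborhood of $N_\rho$.

Let $f=1_{A_1^0}$, and let $\phi\ge0$ be continuous with compact support in $\{|x|\ge\rho\}$. Lemma \ref{shell} and scaling give
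\[
\M\big(\mu_r^f(\phi1_{T_r})\big)\le C\vartheta^{\log_2(\rho/\delta)}.
\]
Take $r=2^{-n}$. By Proposition \ref{lln} and the lower semicontinuity of the mass of open sets,
\[
\cL(\phi1_{N_\rho})\le C\liminf_n\mu_r^f(\phi1_{T_r}).
\]
Fatou's lemma followed by $\delta\downarrow0$ gives $\cL(\phi1_{N_\rho})=0$ almost surely. Letting $\rho\downarrow0$ proves the first assertion.

The closure of a component of $\R^d\setminus\cR$ is a nondegenerate connected subset of $\R^d\setminus\cO$, so it has $\cL$-measure zero. The statement about dimension follows from Theorem \ref{known}, since a measure of finite $s$-energy does not charge sets of dimension less than $s$.
\end{proof}

\section{The interior of the range and proof of Theorem \ref{interior}}\label{s6}

The \emph{skeleton} of the snake is the set $\{W_s(t):0\le s\le\sigma,\ 0\le t<\zeta_s\}$. It is path connected and dense in $\cR$.

\begin{lemma}\label{skel}
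Almost surely the skeleton is contained in $\cO$. In particular $\cO$ is connected and $\overline\cO=\cR$.
\end{lemma}

\begin{proof}
It suffices to work under $\N_0$. We use the spine decomposition (\cite[Proposition IV.2 and Lemma V.5]{LG99}; see also \cite{LGW06}). Under $\N_0(dW)\,ds$, given $\zeta_s=T$, the path $W_s$ is a Brownian motion $\xi$ on $[0,T]$. Given this path, the subtrees branching off it on either side form a Poisson process with intensity $dt\,\N_{\xi_t}$.

Each skeleton point $W_s(t)$ equals $W_{s'}(t)$, with $t<\zeta_{s'}$, for all $s'$ near $s$. Also $0\in\cO$. So it is enough to prove that in the spine decomposition $\xi([\eta,T-\eta])\subset\cO$ with probability one, for each $\eta>0$.

Put $q=5/4$, $q'=q+d-2$ and $\gamma=qq'/2$, and note that $\gamma<\lambda_d$. By \eqref{point}, monotone convergence and scaling, there is a constant $\Lambda$ such that for all $\rho>0$,
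\[
\N_z(\overline B_\rho\subset\cO)\ge k_\rho(z):=\gamma|z|^{-2}1_{\{|z|\ge\Lambda\rho\}}.
\]
The radial $C^1$ solution of $\frac12\Delta\psi=k_\rho\psi$ which equals $1$ on $B_{\Lambda\rho}$ is given outside that ball by
\[
\psi(z)=\frac{q'}{q+q'}\Big(\frac{|z|}{\Lambda\rho}\Big)^q+\frac{q}{q+q'}\Big(\frac{|z|}{\Lambda\rho}\Big)^{-q'}.
\]
Apply optional stopping at the exit time from the ball of radius $\rho^{1/20}$. This time exceeds $\eta$ with probability at most $C\exp(-c\rho^{-1/10})$. Hence, for small $\rho$,
\[
E_0\exp\Big(-\int_0^\eta k_\rho(\xi_s)ds\Big)\le C\rho^{19/16}.
\]

For $t\in[\eta,T-\eta]$, the forward and backward increments of $\xi$ from time $t$ are independent Brownian motions. So the probability that no subtree contains $\overline B(\xi_t,\rho)$ in the interior of its range is at most $C\rho^{19/8}$. Take a grid of times $t$ with spacing $\rho^{17/8}$. With probability at least $1-C\rho^{1/4}$, all the corresponding balls lie in $\cO$. By the modulus of continuity of $\xi$, these balls cover $\xi([\eta,T-\eta])$ with probability tending to one. Let $\rho\downarrow0$.
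\end{proof}

The next lemma is a probabilistic form of the uniqueness of large solutions in subcritical dimensions \cite{Ver01}. We include a short proof.

\begin{lemma}\label{touch}
Let $K$ be a compact set which is the closure of its interior. Then for every $z$,
\[
\N_z(\cR\cap K\ne\emptyset,\ \cR\cap\Int K=\emptyset)=0 .
\]
\end{lemma}

\begin{proof}
For $z\in K$ this holds because $\cR$ contains a neighborhood of $z$. On $K^c$ put $u=u_K$, $v(z)=\N_z(\cR\cap\Int K\ne\emptyset)$ and $\delta(z)=d(z,K)$. As a locally bounded increasing limit of solutions, $v$ solves $\Delta v=v^2$. By \eqref{pde}, \eqref{point} and the density of $\Int K$,
\[
\lambda_d\delta^{-2}\le v\le u\le C\delta^{-2}.
\]
So $\alpha=\sup(u-v)/v$ is finite. The function $w=\alpha v-(u-v)$ is nonnegative, and
\[
(-\Delta+u+v)w=\alpha uv .
\]
Fix $z$ and write $\delta=\delta(z)$. On $B(z,\delta/2)$ we get $(-\Delta+C\delta^{-2})w\ge c\alpha\delta^{-4}$. Comparison with a small multiple of $\alpha\delta^{-4}(\delta^2/4-|\cdot-z|^2)$ gives $w(z)\ge c'\alpha v(z)$, where $c'>0$ does not depend on $z$. Thus $u-v\le(1-c')\alpha v$ everywhere, which forces $\alpha=0$.
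\end{proof}

For $t>0$, each excursion interval of $\zeta$ above $t$ defines a \emph{$t$-subtree} $T$. This is the snake restricted to that interval, with the initial segment $[0,t]$ removed from its paths. Denote its range by $\cR(T)$. By the special Markov property for space-time Brownian motion, given the snake below level $t$ the $t$-subtrees form a Poisson process with intensity $\int X_t(dz)\N_z$. From now on subtrees are taken at rational levels. Almost surely Lemma \ref{skel} holds for all of them.

\begin{lemma}\label{overlap}
Almost surely, if $T$ and $T'$ are subtrees with disjoint time intervals and $\cR(T)\cap\cR(T')\ne\emptyset$, then $\Int\cR(T)\cap\Int\cR(T')\ne\emptyset$.
\end{lemma}

\begin{proof}
Let the levels be $t\le t'$. Then $T'$ is equal to, or is a $(t'-t)$-subtree of, a $t$-subtree $T''\ne T$. By the Mecke formula for pairs of distinct $t$-subtrees, we may regard $K=\cR(T)$ as fixed and $T''$ as sampled from some $\N_z$. By Lemma \ref{skel}, $K$ is the closure of its interior.

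By Lemma \ref{touch} and the Poisson description of subtrees, $\N_z$-a.e.\ neither $T''$ nor any of its $(t'-t)$-subtrees meets $K$ without meeting $\Int K$. So $\cR(T')$ meets $\Int K$. Since $\Int\cR(T')$ is dense in $\cR(T')$, it meets $\Int K$ as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{interior}]
The first statement is Lemma \ref{skel}. Fix a sample for which Lemmas \ref{skel} and \ref{overlap} hold, a point $x\in\partial\cR$, and $\eps>0$. The set $J=\{s:\hat W_s=x\}$ is compact. Since $x\ne0$, we have $\zeta_s>0$ for $s\in J$.

Let $s\in J$. As $t\uparrow\zeta_s$, the closed time intervals of the $t$-subtrees containing $s$ decrease to an interval $I$ on which $\zeta\ge\zeta_s$. If $\zeta_{s'}>\zeta_s$ for some $s'\in I$, then $x=W_{s'}(\zeta_s)$ lies in the skeleton, and hence in $\cO$, which is false. So $\zeta$ is constant on $I$, and $\hat W\equiv x$ there. By continuity, $s$ belongs to the open time interval of a subtree whose range lies in $B(x,\eps)$.

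Finitely many of these intervals cover $J$, and any two are nested or disjoint. Keeping the maximal ones gives disjoint subtrees $T_1,\dots,T_n$ with $x\in\cR(T_i)\subset B(x,\eps)$. By compactness there is a $\delta\in(0,\eps)$ such that
\[
\cR\cap B(x,\delta)\subset\bigcup_i\cR(T_i).
\]
The sets $\Int\cR(T_i)$ are connected, and they meet pairwise by Lemma \ref{overlap}. So their union $\cO'$ is a connected subset of $\cO\cap B(x,\eps)$ whose closure contains $\cR\cap B(x,\delta)$. Every component of the open set $\cO\cap B(x,\delta)$ therefore meets $\cO'$.
\end{proof}

\section{Planar topology and proof of Theorem \ref{plane}}\label{s7}

Let $d=2$ and $S^2=\R^2\cup\{\infty\}$. By a \emph{disc} we mean a closed Jordan domain of $S^2$. We use three classical theorems.
\begin{itemize}
\item A simply connected domain of $S^2$ which omits at least two points, and which is locally connected at each boundary point in the sense of Theorem \ref{interior}, is a Jordan domain \cite[Chapter VI, \S16]{New51}.
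\item For each $\eps>0$, the complement of a locally connected continuum in $S^2$ has only finitely many components of diameter greater than $\eps$ \cite[Chapter VI]{Why42}.
\item If the members of a disjoint sequence of discs with diameters tending to $0$ are collapsed to points, then the quotient of $S^2$ is again a sphere. This is a case of Moore's theorem \cite{Moo25}.
\end{itemize}

Call a nonempty compact set $K\subsetneq S^2$ a \emph{perforation} if
\begin{itemize}
\item[(P1)] each component of $K$ is a point or a disc;
\item[(P2)] for each $\eps>0$, only finitely many components have diameter greater than $\eps$;
\item[(P3)] every neighborhood of a point of $\partial K$ contains a disc component of $K$.
\end{itemize}

\begin{proposition}\label{perf}
Almost surely $K=S^2\setminus\cO$ is a perforation, and the interiors of its disc components are exactly the components of $S^2\setminus\cR$.
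\end{proposition}

\begin{proof}
Let $E$ be a component of $K$ with more than one point. Since $\cO$ is connected, $S^2\setminus E$ is a simply connected domain. Take $x\in\partial E\subset\partial\cR$ and $\eps>0$, and choose $\delta$ as in Theorem \ref{interior}.

Given $y\in B(x,\delta)\setminus E$, follow the segment from $y$ towards $x$ until it first meets $E$. Before that moment it must meet $\cO$, since otherwise $y$ would belong to $E$. So $y$ is joined to $\cO\cap B(x,\delta)$ within $B(x,\delta)\setminus E$. By the choice of $\delta$, all such points $y$ lie in one component of $B(x,\eps)\setminus E$. Thus $S^2\setminus E$ is a Jordan domain, which proves (P1).

The interior of a disc component is disjoint from $\overline\cO=\cR$ and has its boundary in $\cR$. So it is a component of $S^2\setminus\cR$. Conversely, each component of $S^2\setminus\cR$ lies in a component of $K$ which is not a point, and so arises in this way.

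Property (P2) follows because $\cR$, a continuous image of an interval, is a locally connected continuum. The support of $\cL$ is $\partial\cR=\partial K$. So by Theorem \ref{count}, every neighborhood of a point of $\partial K$ meets infinitely many holes. Together with (P2) this gives (P3).
\end{proof}

\begin{proposition}\label{unique}
Let $K,K'$ be perforations which contain $\infty$ in their interiors. There is a homeomorphism of $S^2$ that fixes $\infty$ and maps $K$ onto $K'$.
\end{proposition}

\begin{proof}
A \emph{cell} for $K$ is a disc $Q$ such that $K\cap\partial Q$ is a finite union, possibly empty, of nondegenerate closed arcs, each lying on the boundary of a disc component whose interior is disjoint from $Q$. Every other component that meets $Q$ then lies in $\Int Q$. Call $Q$ \emph{full} if $K\cap\Int Q\ne\emptyset$, and \emph{empty} otherwise. By (P3), a full cell contains infinitely many disc components, and a cell whose boundary meets $K$ is full.

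A \emph{matching} of a cell $Q$ for $K$ with a cell $Q'$ for $K'$ is a homeomorphism $h:\partial Q\to\partial Q'$ with $h(K\cap\partial Q)=K'\cap\partial Q'$. We require that $Q$ and $Q'$ be both full or both empty.

\emph{Step 1: cutting a cell.} We allow two operations.
\begin{itemize}
\item[(A)] Divide $Q$ into two cells by a crosscut which misses $K$ except possibly at its ends.
\item[(B)] Choose a disc component $D\subset\Int Q$, and two disjoint arcs from $\partial Q$ to $\partial D$ which otherwise lie in $\Int Q\setminus K$. This divides $Q$ into $D$ and two full cells. We then say that $D$ is \emph{settled}.
\end{itemize}
In both cases the cuts must not start at endpoints of the maximal arcs of $K\cap\partial Q$.

Such cuts can be found as follows. In $Q$, or in $Q\setminus\Int D$, collapse to points all the components of $K$ lying in the interior. By Moore's theorem the quotient is a disc, or an annulus. The collapsed components form a relatively closed, totally disconnected subset $\Sigma$ of its interior. Such a set is nowhere dense and separates no connected open subset of the interior. So any finite embedded graph which meets the boundary only at vertices can be moved off $\Sigma$ by an arbitrarily small perturbation keeping those vertices fixed. The perturbed graph lifts homeomorphically to $Q$.

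\emph{Step 2: small cells.} Let $\eps>0$. Applying (B) finitely often, settle all the components in $\Int Q$ of diameter at least $\eps$. In each resulting cell pass to the quotient above and identify it with a square. Points have preimages of diameter less than $\eps$, and by compactness so do all sufficiently small sets. Take a fine grid whose boundary vertices avoid the finitely many forbidden points, and move it off $\Sigma$. Cutting along its vertical lines and then along its horizontal edges is a sequence of operations (A). So finitely many operations divide $Q$ into settled discs and cells of diameter less than $\eps$.

\emph{Step 3: copying a cut.} Let $h$ match $Q$ with $Q'$. We claim that each operation in $Q$ can be copied in $Q'$, with endpoints corresponding under $h$, so that $h$ extends to matchings of the new cells.

For (B), choose any disc component $D'\subset\Int Q'$ and two cuts as in Step 1. Extend $h$ over the cuts, and then over the two arcs of $\partial D$. All the new cells are full.

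For (A) with both new cells full, choose the crosscut in $Q'$ so that it separates two disc components. This is possible by Step 1.

For (A) with an empty new cell, the arc $I\subset\partial Q$ bordering that cell misses $K$, so $h(I)$ misses $K'$. Take the crosscut so close to $h(I)$ that it cuts off an empty cell. The two remaining cells are then both full or both empty. In each case of (A), extend $h$ over the crosscut. The claim follows.

\emph{Step 4: the limit.} Settle the discs of $K$ and $K'$ that contain $\infty$, and choose a homeomorphism between them which fixes $\infty$. It matches the closures of their complements, which are full cells. At stage $n$ apply Step 2 with $\eps=1/n$ to all current cells, on the side of $K$ for odd $n$ and on the side of $K'$ for even $n$. Copy the cuts on the other side by Step 3.

By the Schoenflies theorem, the boundary maps at stage $n$ extend to a homeomorphism $h_n$ of $S^2$ taking cells to matched cells and settled discs to settled discs. We keep it unchanged on discs settled earlier. All later maps respect the same correspondence of cells, and the cell diameters tend to zero on both sides. Hence $h_n$ and $h_n^{-1}$ converge uniformly, to a homeomorphism $h$ and its inverse.

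A point of $K$ lies either in a settled disc or, at every stage, in a full cell. Since $K'$ is closed, its image belongs to $K'$ in both cases. By symmetry $h(K)=K'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{plane}]
Let $K=S^2\setminus\cO$. The components of $\partial\cR=\partial K$ are the boundaries of the components of $K$, so (a) follows from Proposition \ref{perf}. For (b), fix one perforation $K_*$ with $\infty$ in its interior; such a set exists by Proposition \ref{perf}. Let $\cR_*$ be the closure of $S^2\setminus K_*$. Proposition \ref{unique} gives a homeomorphism of $\R^2$ which maps $\cO$ onto $S^2\setminus K_*$, and hence $\cR=\overline\cO$ onto $\cR_*$.
\end{proof}

\end{document}
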